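# How to Clear a Pocket with a Nearly Shortest Toolpath

Claude

*Autonomous unpublished manuscript*

## Abstract

The milling problem asks for a shortest closed path along which a circular tool sweeps a given pocket without ever leaving it. The best known approximation factor has been $2.5$ since the work of Arkin, Fekete, and Mitchell. We give a polynomial-time approximation scheme. For a pocket bounded by $n$ line segments and circular arcs, with any number of islands, it finds in time $n^{\mathrm{poly}(1/\varepsilon)}$ a toolpath at most $1+\varepsilon$ times as long as the shortest one. The tool sweeps every point of the pocket and no other point, and nothing is assumed about the size of the pocket or of its features. A large pocket can require arbitrarily many moves, and the path is then returned in compressed form.

## 1 Introduction

A milling machine makes a pocket in a workpiece by moving a rotating tool through it. Seen from above, the tool is a disk that must pass over all of the pocket and over nothing else. Abrahamsen and Thorup [1] showed how to choose the last pass along the wall so that it removes as much as possible under a curvature bound. They take the interior as already cleared and leave aside the moves between different boundary cycles. Here we consider the whole job and ask for the shortest path that does it.

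Let the tool be the closed unit disk $D$. A *pocket* is a compact region $S$ bounded by $n$ line segments and circular arcs of arbitrary radii. It may have holes, called *islands*, and its boundary cycles may touch. The center of the tool must stay in $S^-=\{x: x+D\subseteq S\}$. A *toolpath* is a closed curve $T\subseteq S^-$ with $T\oplus D=S$, where $\oplus$ is the Minkowski sum. The *milling problem* is to find a shortest toolpath, and we denote its length by $\mathrm{OPT}$.

We assume that a toolpath exists. If some parts of the pocket are out of reach, such as the convex corners of a polygon, one chooses a component $P$ of $S^-$ and replaces $S$ by the reachable part $P\oplus D$.

We show how to compute a toolpath of length at most $(1+\varepsilon)\mathrm{OPT}$. If $S$ has area $A$, the path can be listed explicitly in time $(n+A)^{\mathrm{poly}(1/\varepsilon)}$ (Theorem 3.6). Some dependence on $A$ is unavoidable for explicit output, since a square pocket with rounded corners needs $\Omega(\sqrt A)$ segments and arcs. A compressed description can be computed in time $n^{\mathrm{poly}(1/\varepsilon)}$, whatever the area (Theorem 4.3).

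### 1.1 Previous work

Arkin, Fekete, and Mitchell [2] proved that milling is NP-hard in general. They gave a $2.5$-approximation that combines a pass along the boundary with parallel strips, and an $11/5$-approximation for a square tool in a simple rectilinear polygon. These are recorded as the best known factors in [3], and we know of no later improvement for a circular tool. Variants with turn costs [3], several tools [5], and scan costs [14] have also been studied.

If the tool may leave the region, one obtains the lawn mowing problem [2], whose optimal solutions need not be expressible by radicals [13]. The closest approximation schemes we know are for visiting finitely many unit disks in the plane without obstacles. Dumitrescu and Mitchell [11] treated disjoint disks, and Bandyapadhyay, Clinch, Lochet, Lokshtanov, Saurabh, and Xue [6] treated overlapping ones.

### 1.2 Approaches based on grids and planar graphs

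It is natural to round the pocket to a grid and apply a known scheme for traveling salesman tours. This meets three difficulties.

- There is no slack at the wall. A corridor of width exactly $2$ is cleared by one pass, while any slightly wider corridor needs two. Arbitrarily small features can thus change the optimum by a constant factor.
- Islands prevent the patching step of the Euclidean schemes, because two nearby strands of a tour may have no short connection.
- The tool can reach into a gap that it cannot pass through. The material there may be removed from either side, so covering constraints link parts of the tour that are far apart in $S^-$.

We first show that a nearly optimal path does all its covering from *forced* points, which every toolpath contains, and from a finite set of *marks*. The marks have bounded density except near very narrow gaps, and those gaps have a simple planar structure. We then follow the usual plan for planar graphs: build a light spanner [15], and contract cheap separators recursively, in the spirit of Arora, Grigni, Karger, Klein, and Woloszyn [4]. The covering constraints destroy planarity. We deal with this by contracting only intervals of one fixed curve, and proving that any family of such intervals interacts as a sparse string graph.

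### 1.3 Outline of the paper

Section 2 contains the geometric lemmas. Section 3 gives the algorithm whose running time depends on the area, and Section 4 removes that dependence.

## 2 Mathematical foundation

### 2.1 General notation and conventions

We write $B(p)=p+D$ and $C(p)=\partial B(p)$, and $\|pq\|$ for distance. The length $|T|$ of a curve or multigraph counts repeated parts repeatedly. Line segments count as *arcs*, and we split arcs so that none spans more than $\pi$. A *detour* follows a path and returns along it.

We take $1/\varepsilon$ to be a sufficiently large integer, put $h=\varepsilon^4$, and prove a factor $1+O(\varepsilon)$. All constants hidden by $O$ and $\mathrm{poly}$ are absolute. The model of computation is the real RAM with rounding, in which elementary operations on arcs take constant time.

Let $P$ be the component of $S^-$ that contains the toolpaths; it is unique by Lemma 2.1(a) below. Its boundary consists of $O(n)$ arcs and can be found from the Voronoi diagram of $\partial S$ [18]. Parts of $P$ may degenerate to curves or points. We use two elementary facts.

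**(E1)** Every point outside $P$ and sufficiently close to $P$ lies in the interior of a disk $B(w)$ with $w\notin S$. This interior misses $P$. In particular, each component of $\mathbb R^2\setminus P$ contains an open unit disk.

**(E2)** The unit neighborhood of a connected union of curves of total length $\ell$ has area at most $2\ell+\pi$.

### 2.2 Forced points and tips

Since $S$ is a union of unit disks, its interior angles are at least $\pi$. A vertex with a larger angle is a *tip*. For an inner point $a$ of a boundary arc, let $\nu(a)$ be the inward unit normal. Let $F$ be the closure of the set of all points $a+\nu(a)$. We call the points of $F$ *forced*.

The inward normals at a tip $v$ define an arc of $C(v)$, the *fan* of $v$. It has length at most $\pi$, and its ends are forced. The tip is *sharp* if its fan is longer than $1$. If a disk in $S$ touches $\partial S$ at $v$ and has its center in the unit direction $u$ from $v$, then either $v+u$ is forced or $v$ is a tip with $v+u$ on its fan.

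**Lemma 2.1.**
*(a) Every toolpath contains $F$.*
*(b) $A\le 2\,\mathrm{OPT}+\pi$ and $\mathrm{OPT}\ge 2\operatorname{diam}P$.*
*(c) The length of $\partial P$ is $O(\mathrm{OPT})$, and it is $O(1)$ within each unit square.*

*Proof.* The only unit disk in $S$ containing $a$ is $B(a+\nu(a))$, and a toolpath is a closed set. This gives (a). The first part of (b) is (E2). For the second, $T\oplus D=P\oplus D$ implies that $T$ and $P$ have the same convex hull.

For (c), join each point of $\partial P$ to a nearest point of $\partial S$. These unit segments have disjoint interiors, and the concave arcs of $\partial P$ have radius at least $1$. For $\tau\le1$, the initial parts of length $\tau$ of the segments from a portion of length $\ell$ therefore sweep an area of at least $\ell\tau/2$.

Taking $\tau=1$ gives the local bound and $|\partial P|\le 2A$, which suffices if $\operatorname{diam}P>1$. Otherwise take $\tau=\operatorname{diam}P$. The swept area is then at most $4\pi\tau^2$, so $|\partial P|\le8\pi\tau$. ∎

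The next lemma says that only a sharp tip can stop the tool from approaching a point that $F$ does not cover.

**Lemma 2.2.** *Let $B(p)\cap F=\emptyset$ and $z\in P\cap B(p)$, $z\ne p$. Suppose that a ray from $z$, at an angle of at most $3^\circ$ to $p-z$, contains points outside $P$ arbitrarily close to $z$. Then $z$ is on the fan of a tip $v$ with $\|pv\|<3/2$, and $B(p)\cap C(v)$ is an arc of length more than $1.4$ contained in that fan.*

*Proof.* Let $d$ be the direction of the ray. By (E1) there are $t_j\downarrow0$ and $v_j\notin S$ with $z+t_jd$ in the interior of $B(v_j)$. Since $\|zv_j\|\ge1$, we have $\langle v_j-z,d\rangle>0$. A limit point $v$ of the $v_j$ lies on $\partial S$ and satisfies $\|zv\|=1$ and $\langle v-z,d\rangle\ge0$. Hence $\|pv\|^2\le2+2\sin3^\circ<9/4$.

As $z$ is not forced, it is on the fan of $v$. The arc $B(p)\cap C(v)$ has length $2\arccos(\|pv\|/2)>1.4$. It contains $z$ and neither end of the fan, so it lies in the fan. ∎

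It follows that

$$\operatorname{diam}P\le1\quad\Longrightarrow\quad F\oplus D=S. \tag{1}$$

Indeed, suppose that $p\in S$ and $B(p)$ misses $F$. Then $p\notin P$, and the lemma applies to a point $z\in P$ nearest to $p$. The ends of the resulting fan are in $P$ and more than $1$ apart, a contradiction.

**Lemma 2.3.** *For every tip $v$, the set $P\cap C(v)$ has at most $12$ components.*

*Proof.* Suppose there are more. By (E1), each gap between consecutive components contains a nonempty open arc $C(v)\cap\operatorname{int}B(w)$ with $w\notin S$. This arc is centered in the direction of $w$ and has half-angle $\arccos(\|vw\|/2)$.

Two consecutive such points $w,w'$ are less than $30^\circ$ apart as seen from $v$. A component lies between their arcs, so both half-angles are below $30^\circ$ and $\sqrt3<\|vw\|,\|vw'\|<2$. All sides of the triangle $vww'$ are shorter than $2$, so they miss $P$. The side $ww'$ has distance at least $\sqrt3\cos15^\circ>1$ from $v$. The triangle therefore separates one component from the others, although $P$ is connected. ∎

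### 2.3 Necks

A *neck* is a pair of distinct points $v,w\in\partial S$ on the boundary of a disk of radius at most $\varepsilon$ contained in $S$. Its *width* is $g=\|vw\|\le2\varepsilon$. Its *rhombus* has as corners $v$, $w$, and the two points at distance $1/4$ from both.

**Lemma 2.4.**
*(a) The points of a neck $\{v,w\}$ are sharp tips, and the fan of $v$ contains $C(v)\cap\operatorname{int}B(w)$.*
*(b) For each point of the rhombus, all nearest points of $\partial S$ are in $\{v,w\}$. No tip is in two necks, the rhombi are pairwise disjoint, and the widths sum to $O(A)$.*
*(c) The number of sharp tips outside necks is $O(A/\varepsilon^2)$, and it is $O(1/\varepsilon^2)$ in each unit square.*

*Proof.* Let any disk of radius less than $1$ in $S$ touch $\partial S$ at $v$ and $w$. Let $o\in C(v)$ lie in the direction of its center. Then $\|ow\|<1$, so $o$ is not forced. Hence $v$ is a tip with $o$ on its fan. The ends of the fan are outside $\operatorname{int}B(w)$, so the fan contains $C(v)\cap\operatorname{int}B(w)$. This proves (a).

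No disk of radius at most $1/4$ in $S$ touches $\partial S$ at three points. Otherwise one of the points would see the other two at an angle of at least $60^\circ$. Its fan would extend by $\arccos(1/4)>75^\circ$ beyond each of these two directions, and would exceed $180^\circ$.

Now move the center of the disk defining a neck along the bisector of $v$ and $w$. The direction from $v$ to the center stays strictly inside the fan of $v$, and likewise for $w$. The disk can therefore leave $S$ only after touching a third point. So all disks of radius at most $1/4$ through $v$ and $w$ lie in $S$ and touch no third point. Each point of the rhombus is on a radius to $v$ or $w$ of one of them, which gives the first claim of (b).

The angle of the rhombus at $v$ exceeds $90^\circ$ and lies within the fan. If $v$ were in two necks, these angles would overlap. We would get two disks in $S$ of radius at most $1/4$, internally tangent at $v$, with different second contact points. This is impossible whether their radii are different or equal. The rhombi are thus disjoint, and each has area at least $g/5$.

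Finally, let $v$ be a sharp tip in no neck. A disk touching $v$, with center in a direction strictly inside the fan, can be grown to radius $\varepsilon$ without a second contact. So $v$ is the unique nearest boundary point throughout an open sector of radius $\varepsilon$ and area at least $\varepsilon^2/2$. These sectors are disjoint, which gives (c). ∎

**Lemma 2.5.** *Let $\{v,w\}$ be a neck of width $g$. The part of the fan of $v$ in $P$ has length $O(g)$. If $p$, $z$, and $v$ are as in Lemma 2.2, then $p$ is in the rhombus of the neck and $\|pz\|\ge1-O(g^2)$.*

*Proof.* Put $v=(0,0)$ and $w=(g,0)$, and let $c$ be the upper point of $C(v)\cap C(w)$. The fan of $v$ contains the arc from $c$ through $(1,0)$ to the mirror image of $c$, and it has length at most $\pi$. So its points in $P$, including its upper and lower ends $a,a'$, satisfy $|x|\le g/2$. This proves the first claim. In the same way, the ends $b,b'$ of the fan of $w$ satisfy $|x-g|\le g/2$.

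By symmetry, assume that $z$ is between $a$ and $c$. The arc $B(p)\cap C(v)$ is longer than $1.4$ and contains $z$ but not $a$, so it contains $c$. Thus $p$ is closer to $c$ than to the forced points $a$ and $b$. This means that $\langle p-v,c-a\rangle>0$ and $\langle p-w,c-b\rangle>0$. The vector $c-a$ points right and $c-b$ points left, both with slope at most $g$ in absolute value. Hence

$$-g|p_y|\le p_x\le g+g|p_y|. \tag{2}$$

In particular $p_x=O(g)$, since $|p_y|<3/2$.

As $p\notin B(a)\cup B(a')$, we have $p_x^2+p_y^2\ge1.9|p_y|-g|p_x|$. Using $p_y^2\le1.5|p_y|$, we get $|p_y|=O(g)|p_x|$. The same argument with $b,b'$ gives $|p_y|=O(g)|p_x-g|$. Together with (2), these bounds force $0\le p_x\le g$. The sides of the rhombus have slope $\Omega(1/g)$, so it contains $p$. Finally, $\|pz\|\ge z_y-p_y\ge1-O(g^2)$. ∎

### 2.4 Two ways to modify a curve

The first lemma adds short spikes, so that lattice points take over the covering wherever there is room.

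**Lemma 2.6.** *Let $T$ be a curve in a closed set $X$. There are segments in $X$ of total length $O(\varepsilon)(|T|+1)$, each joining a point of $T$ to a point of $h\mathbb Z^2$, with the following property. Let $x\in T$ and $p=x+\rho e$, where $e$ is a unit vector and $0\le\rho\le1+h$. If $X$ contains the sector with apex $x$, axis $e$, half-angle $2^\circ$, and radius $1000h$, then one of these lattice points is within distance $1-h$ of $p$.*

*Proof.* Cut $T$ into $O(|T|/\varepsilon^2+1)$ pieces of length at most $\varepsilon^2$. Fix a piece and one of $360$ equally spaced directions $u$. Let $X_u$ be the compact set of points of the piece at which the sector with axis $u$, half-angle $1^\circ$, and radius $1000h$ fits in $X$.

We choose $O(1/\varepsilon)$ points of $X_u$ whose maximum in every direction is within $h$ of the maximum over $X_u$. This is the standard approximation of convex sets [10]: go around the convex hull, and select extreme points so that consecutive ones are joined by a hull edge or by a boundary portion of length at most $\varepsilon^3$ and turning at most $\varepsilon$.

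The sector at each selected point $y$ contains a disk of radius $h$ centered at $y+500hu$. Join $y$ to a lattice point in this disk. The segments have length $O(\varepsilon^3)$ per piece.

Given $x$ and $e$, take $u$ within $1^\circ$ of $e$, so that $x\in X_u$. Some selected $y$ has $\langle y-x,e\rangle\ge-h$. Its lattice point $q$ satisfies $\langle q-x,e\rangle\ge400h$ and $\|qx\|\le2\varepsilon^2$. Therefore $\|qp\|^2\le4h-800h\rho+\rho^2$. This is convex in $\rho$, and it is at most $(1-h)^2$ at both $\rho=0$ and $\rho=1+h$. ∎

The second lemma bounds the complexity of a curve that has to contain given arcs.

**Lemma 2.7.** *Let $X$ be $P$ or a rectangle. Let $Y\subseteq X$ be a plane graph with $m$ vertices and edges in total, whose edges are arcs. Let $T\subseteq X$ be a curve that contains $Y$ and is closed or has its ends at vertices of $Y$. For every $\tau>0$ there is another such curve, closed or with the same ends, of length at most $|T|+\tau$, consisting of $O(m)$ subarcs of edges of $Y$ and shortest paths in $X$ between points of $Y$.*

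*Proof.* Remove a tiny portion at both ends of each edge; these portions are restored by detours at the end. The vertices and shortened edges form disjoint closed arcs $\alpha_1,\dots,\alpha_m$, some of which are points.

Only finitely many excursions of $T$ from $\bigcup\alpha_i$ join different arcs. Keep these, and keep finitely many others so that the remaining excursions have negligible total length. Replace each remaining one by the subarc between its ends, which is at most $\pi/2$ times as long. Between kept excursions the curve now stays on one arc. There we replace it by at most three monotone moves with the same range and the same ends, which does not make it longer.

We obtain a finite connected multigraph with all vertices on the arcs $\alpha_i$. Delete one copy of each $\alpha_i$. All odd vertices of the rest are ends of arcs, so the rest decomposes into at most $m$ open trails and some closed trails.

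The incidence graph between arcs and trails is connected. A minimal subtree of it containing all the arcs has at most $2m$ edges. For each of these, fix a vertex shared by the arc and the trail. Discard the closed trails with no fixed vertex, and replace each portion of a trail between consecutive fixed vertices or ends by a shortest path. Together with the arcs, this gives a connected multigraph of size $O(m)$ with the same odd vertices as before. Take an Euler trail. ∎

## 3 Algorithm

### 3.1 Preliminaries

Suppose first that $\operatorname{diam}P>1$, so that $\mathrm{OPT}\ge2$ and $A=O(\mathrm{OPT})$. For a sharp tip $v$, put $h_v=\varepsilon g$ if $v$ is in a neck of width $g$, and $h_v=h$ otherwise. Cut its fan into four equal *quarters*. For each quarter $J$, divide each component of $J\cap P$ evenly into as few pieces of length at most $h_v$ as possible. The ends of the pieces are the *marks* of $v$.

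The marks of a tip in a neck are the *marks of that neck*. The marks of the other sharp tips and the points of $h\mathbb Z^2\cap P$ are *coarse marks*. By Lemmas 2.3–2.5, each neck has $O(1/\varepsilon)$ marks, and each unit square contains $\mathrm{poly}(1/\varepsilon)$ coarse marks.

For $p\in S\setminus(F\oplus D)$, the *group* of $p$ consists of the coarse marks in $B(p)$ and, if $p$ is in the rhombus of a neck, the marks of that neck in $B(p)$. A group has diameter at most $2$ and involves at most one neck. There are polynomially many groups. We find them from the arrangement of $\partial S$, the boundary of $F\oplus D$, the rhombi, and the unit circles around the marks. If $\operatorname{diam}P\le1$, we use no marks, and by (1) there are no groups.

A closed curve in $P$ is *admissible* if it contains $F$ and visits a mark in every group. Every admissible curve is a toolpath.

> **Algorithm 1:** ClearPocket$(S,\varepsilon)$
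> 1. Compute $P$, $F$, the marks, and the groups.
> 2. Build a light plane graph $H\subseteq P$ that contains a nearly optimal admissible walk.
> 3. Find a short forest $Z\subseteq H$ whose contraction leaves logarithmic treewidth, even when each group is made a clique.
> 4. Solve the contracted problem exactly, expand $Z$, and return the resulting walk.

### 3.2 Covering from the marks

**Lemma 3.1.** *There is an admissible curve of length at most $(1+O(\varepsilon))\mathrm{OPT}$.*

*Proof.* We may assume that $\operatorname{diam}P>1$. Let $T$ be an optimal toolpath. Add detours along the segments that Lemma 2.6 gives for $X=P$.

Next consider a quarter $J$ of the fan of a sharp tip $v$. Let $E_J$ be the compact set of points of $J$ that can be joined to $T$ by a segment in $P$ of length at most $c_0h_v$, where $c_0$ is a large constant. If $E_J\ne\emptyset$, add two detours. One goes to the first point of $E_J$ and continues backward along $J$ until it is at a mark of $v$. The other goes to the last point and continues forward in the same way. Both stay in $P$. By Lemma 2.4, the total length of these detours is $O(\sum_vh_v)=O(hA/\varepsilon^2+\varepsilon A)=O(\varepsilon)\mathrm{OPT}$.

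Let $p\in S\setminus(F\oplus D)$. The curve $T$ meets $B(p)$ and contains forced points outside it, so some $x\in T$ has $\|xp\|=1$. If the sector of Lemma 2.6 from $x$ toward $p$ lies in $P$, we have visited a coarse mark in $B(p)$.

Otherwise, a ray from $x$ in this sector first leaves $P$ at a point $z$ with $t=\|xz\|\le1000h$. Then $\|pz\|\le1-t/2$, and Lemma 2.2 puts $z$ on a quarter $J$ of the fan of a sharp tip $v$. If $v$ is in a neck, Lemma 2.5 shows that $p$ is in its rhombus and $t=O(g^2)=O(h_v)$. So $z\in E_J$ whether or not $v$ is in a neck.

The arc $B(p)\cap C(v)$ is longer than $J$ and contains $z$. It therefore contains all of $J$ before $z$ or all of $J$ after $z$. One of the two detours for $J$ thus reaches a mark in the group of $p$. ∎

### 3.3 A light plane graph

We use Klein's subset spanner [15]. Given an edge-weighted planar graph and a set of terminals, it finds in polynomial time a subgraph that preserves distances between terminals up to a factor $1+\varepsilon$, and whose weight is $O(\varepsilon^{-4})$ times that of a minimum Steiner tree for the terminals.

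**Lemma 3.2.** *In time polynomial in $n+A$ and $1/\varepsilon$, we can construct a connected plane graph $H\subseteq P$ that contains $F$, has the marks as vertices, and has the following properties.*

1. *$|H|=O(\varepsilon^{-8})\mathrm{OPT}$.*
2. *Each edge has diameter at most $1$, and $H$ has length $\mathrm{poly}(1/\varepsilon)$ in each unit square.*
3. *$H$ contains an admissible closed walk of length at most $(1+O(\varepsilon))\mathrm{OPT}$.*

*Proof.* Let $M$ consist of $\partial P$ and, if $\operatorname{diam}P>1$, the parts in $P$ of the grid lines of $h\mathbb Z^2$. Make the marks and the vertices of $F$ vertices of $M$. By Lemma 2.1, $|M|=O(\mathrm{OPT}/h)$, and $M$ has length $O(1/h)$ in each unit square.

Each face of $M$ in $P$ has diameter at most $1$. By (E1) it cannot surround a point outside $P$, so it is simply connected and its boundary is connected. As $P$ is connected, so is $M$.

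Apply Lemma 2.7 to the curve of Lemma 3.1, with $Y$ consisting of $F$ and the visited marks. A shortest path in $P$ consists of polynomially many segments and boundary arcs. So we get an admissible curve of length at most $(1+O(\varepsilon))\mathrm{OPT}$ with at most $q$ pieces, for a known polynomial bound $q$, each of which runs along $M$ or crosses one face.

Subdivide $M$ into edges of length at most $\varepsilon^5|M|/q$, and call its vertices *terminals*. At each junction between two pieces, insert detours that run over the whole edge containing the junction. This costs $O(\varepsilon)\mathrm{OPT}$. Then delete all partial excursions into an edge that return to the same terminal. The curve is still admissible. It now consists of whole edges of $M$ and of paths between terminals in the closure of a single face.

For each face $f\subseteq P$, overlay $\partial f$ with shortest paths in $\bar f$ between all pairs of its terminals. These paths are computed from the tangent visibility graph. Apply Klein's theorem to the overlay. Since $\partial f$ is connected, the spanner has length $O(\varepsilon^{-4})|\partial f|$. Let $H$ be the union of $M$ and these spanners. Properties 1 and 2 follow from the bounds on $M$. For property 3, replace each path through a face by a spanner path. ∎

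### 3.4 Contracting to logarithmic treewidth

Let $G$ be obtained from $H$ by making each group a clique. The new edges record constraints and cannot be traveled. We first redraw $G$ so that its vertices lie along one curve.

For each neck $\{v,w\}$, draw a *connector*, consisting of the segment $vw$ and the segments from $v$ and $w$ to their marks. Apart from the marks, its points are closer than $1$ to $\partial S$ and have their nearest boundary points in $\{v,w\}$. Hence connectors meet $H$ and each other only at marks.

Take a spanning tree of $H$ and draw a simple closed curve, the *spine*, closely around it. Put a *node* on the spine each time it passes a vertex of the tree, and each time it is crossed by a non-tree edge or a connector. Each node is a *copy* of the vertex next to it. The following sets are *links*:

- the parts of the spine between consecutive nodes;
- noncrossing chords inside the spine that join the copies of each vertex in a path;
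- the parts outside the spine of the non-tree edges and of the connectors.

Links meet only at nodes, have diameter less than $3$, and stay connected when their nodes are removed. Choose $\lambda=\mathrm{poly}(1/\varepsilon)$ so that each link has at most $\lambda$ nodes, and each disk of radius $20$ contains at most $\lambda$ coarse marks and at most length $\lambda$ of the spine.

Define a graph $G^*$ on the nodes as follows. Two nodes on a common link are adjacent. For each coarse mark $x$, fix one copy $x^*$ and join it to all copies of vertices within distance $2$ of $x$. Contracting the chords turns $G^*$ into a supergraph of $G$, because two marks in a group either include a coarse mark or belong to the same neck.

Number the nodes along the spine. An *interval* is a set of consecutive nodes, and its *body* is the part of the spine from its first to its last node.

A *string graph* is an intersection graph of path-connected sets in the plane. Every string graph with $e$ edges has a balanced vertex separator of size $O(\sqrt e)$. This was stated by Lee [17], whose proof had a gap, and proved by Davies, Rzążewski, Spalding-Jamieson, and Walczak [9].

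**Lemma 3.3.** *There is $\kappa=\mathrm{poly}(1/\varepsilon)$ such that, for any $m$ disjoint intervals, contracting them in $G^*$ and deleting all other nodes gives a graph of treewidth at most $\kappa\sqrt m$.*

*Proof.* The *string* of an interval $I$ is the union of its body, all links with a node in $I$ (omitting nodes outside $I$), and the disks of radius $3$ around the coarse marks $x$ with $x^*\in I$. Strings are path-connected, and adjacent intervals have intersecting strings.

We show that only $O(\lambda^2m)$ pairs of strings intersect. The same bound then holds for every subfamily, and recursive use of the separator theorem gives the lemma. The counting uses the sampling method of Clarkson and Shor [8].

*Pairs that share a link.* Fix one shared link for each such pair. Sample each interval independently with probability $1/\lambda$. A pair *survives* if it is sampled and no other interval with a node on its link is sampled, which has probability $\Omega(\lambda^{-2})$. Surviving pairs use different links, so they form a planar graph on the sampled bodies. This graph has at most $3m/\lambda$ edges in expectation. Hence there are $O(\lambda m)$ such pairs.

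*All other pairs.* Here the disk of a coarse mark $x$ with $x^*\in I$ meets the string of another interval $I'$, so $I'$ has a node within distance $7$ of $x^*$. Call an interval *short* if its body has length less than $1$, and *long* otherwise. At most $\lambda$ long bodies come within distance $15$ of any point, since each has length at least $1$ within distance $16$.

A short $I'$ is close enough to at most $\lambda$ coarse marks, which accounts for at most $\lambda m$ pairs. A short $I$ has at most $\lambda$ coarse marks, each close enough to at most $\lambda$ long intervals, which accounts for at most $\lambda^2m$ pairs.

For a pair of long intervals, fix a segment of length at most $7$ that joins the two bodies and meets them only at its ends. Sample the long intervals with probability $1/\lambda$. A pair survives if it is sampled and no other sampled body comes within distance $15$ of the first end of its segment. Again this has probability $\Omega(\lambda^{-2})$. The segment of a surviving pair meets no other sampled body and no segment of another surviving pair. So planarity gives $O(\lambda m)$ pairs as before. ∎

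**Lemma 3.4.** *In time $(n+A)^{\mathrm{poly}(1/\varepsilon)}$ we can find a forest $Z\subseteq H$ with $|Z|=O(\varepsilon)\mathrm{OPT}$ and a tree decomposition of $G/Z$ of width $\mathrm{poly}(1/\varepsilon)\log(n+A)$.*

*Proof.* Give a spine edge the length of the tree edge that it follows, or weight $0$ if it joins two copies of one vertex. For a set $U$ of nodes, let $\omega(U)$ be the weight of the spine edges with both ends in $U$. Let $N$ be the number of nodes, and put

$$k=\lceil 24\kappa\varepsilon^{-9}(1+\log_2N)\rceil,\qquad b=24\kappa k\le k^2.$$

We partition the nodes into *final* intervals by recursion. A call receives a set $U$ of unassigned nodes and a family $\mathcal B$ of at most $b$ final intervals that contains all neighbors of $U$ outside $U$. Initially $U$ contains all nodes and $\mathcal B$ is empty.

Since consecutive nodes are adjacent, $U$ is a union of at most $b+1$ intervals. With at most $k^2$ further cuts, we divide it into intervals of weight at most $\omega(U)/k^2$ each. Together with $\mathcal B$, these are at most $4k^2$ intervals. By Lemma 3.3, their contracted graph has treewidth at most $2\kappa k$. Korhonen's algorithm [16] finds a decomposition of width at most $4\kappa k+1$ in time $2^{O(\kappa k)}$.

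The union of two suitable bags is a set $\mathcal S$ of at most $12\kappa k$ intervals such that each component of the rest contains at most half of the nodes of $U$ and at most half of the members of $\mathcal B$. Make the intervals in $\mathcal S$ final, and create the bag $\mathcal B\cup\mathcal S$. Recurse on the unassigned nodes of each component. The new family consists of $\mathcal S$ and the members of $\mathcal B$ in that component, and it has at most $b/2+12\kappa k=b$ members.

The bags form a tree decomposition of width $O(\kappa k)$ of $G^*$ with the final intervals contracted. The recursion has at most $1+\log_2N$ levels. The sets $U$ on one level are disjoint, and each call finalizes weight at most $12\kappa\,\omega(U)/k$. The spine has weight at most $2|H|$, so the final intervals have total weight at most $\varepsilon^9|H|=O(\varepsilon)\mathrm{OPT}$.

Let $Z$ consist of the tree edges followed inside final intervals. Contracting the chords as well shows that $G/Z$ is a minor of the contracted $G^*$, so it inherits the decomposition. ∎

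### 3.5 Solving the contracted problem

**Lemma 3.5.** *In time $(n+A)^{\mathrm{poly}(1/\varepsilon)}$ we can find an admissible closed walk in $H$ that is at most $2|Z|$ longer than the shortest one.*

*Proof.* In $H/Z$ we seek a shortest connected multigraph, possibly a single vertex, that has even degrees, uses each edge at most twice, contains the image of $F$, and meets the image of every group. Every admissible walk in $H$ yields such a multigraph of no greater length.

Guess one of its vertices, add it to all bags, and use dynamic programming over the tree decomposition. A partial solution is represented by the vertices of the bag that it uses, their degree parities, and their partition into components. Each group is a clique in $G/Z$, so it lies in a bag where we can check it.

To limit the number of partitions we use a theorem of Bodlaender, Cygan, Kratsch, and Nederlof [7]. A family of weighted partitions of a $t$-element set can be reduced to at most $2^t$ members, in time $2^{O(t)}$ times its size, such that for every partition $\Pi$ the least weight of a member whose join with $\Pi$ has one class is unchanged. Applying this after each step, as in their Steiner tree algorithm, gives an optimal solution in time $2^{O(t)}$ times a polynomial, where $t$ is the width.

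Each vertex of the solution stands for a tree of $Z$ with an even number of edge ends attached. Add each edge of this tree once or twice so that all degrees become even. An Euler tour of the result is admissible. ∎

Lemmas 3.2, 3.4, and 3.5 together give the following.

**Theorem 3.6.** *Given a pocket with $n$ arcs and area $A$, Algorithm 1 computes in time $(n+A)^{\mathrm{poly}(1/\varepsilon)}$ a toolpath made of line segments and circular arcs whose length is at most $(1+O(\varepsilon))\mathrm{OPT}$.*

## 4 Implementation for large pockets

If $A\le n/\varepsilon^{c_1}$ for a constant $c_1$, Theorem 3.6 already gives polynomial time. So assume that $A>n/\varepsilon^{c_1}$, with $c_1$ so large that every additive term $n\,\mathrm{poly}(1/\varepsilon)$ below is at most $\varepsilon A=O(\varepsilon)\mathrm{OPT}$. Such a pocket consists essentially of wide areas, where parallel strips are nearly optimal, and long channels, where one pattern can be repeated. Put

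$$W=1/\varepsilon,\qquad \zeta=\varepsilon^5,\qquad K=W/\zeta.$$

For the analysis, fix a toolpath $T$ as in Theorem 3.6. It is a closed walk in a finite plane graph and traverses all of $F$.

### 4.1 Channels

The medial axis of $S$ has $O(n)$ edges [18]. A point $\mu$ on an edge has distance $r$ from $\partial S$ and two contact points $\mu+ru_\pm$. The segments to the contact points are its *spokes*. Cut the edges into $n\,\mathrm{poly}(1/\varepsilon)$ pieces such that, on each piece, $r$ is monotone, $u_+$ and $u_-$ turn by at most $\zeta$, and one of the following holds:

- $r\ge W$;
- $r\le3/2$, in which case the piece is *thin*;
- $3/2\le r\le W$ and $r-1$ varies by a factor of at most $1+\zeta$, in which case it is *thick*.

Consider a thin or thick piece of length at least $2K$. Its tangent bisects the spokes, so it turns by at most $\zeta$. Parametrize the piece by the coordinate $\sigma$ along its initial tangent, and trim it so that $\sigma$ ranges over $[0,L]$, where $L$ is the largest possible multiple of $K$.

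The derivative $r'=-\langle u_\pm,\mu'\rangle$ varies by $O(\zeta)$, and its average is at most $W/L\le\zeta$ in absolute value. Thus $r'=O(\zeta)$, and the spokes are perpendicular to the piece up to an angle $O(\zeta)$.

Each contact point travels a distance of at least $L/2$ while its normal turns by at most $\zeta$. So the contacts lie on arcs of radius at least $L/(2\zeta)$. Differentiating $\mu+ru_\pm$ then gives $|u_\pm'|=O(\zeta/L)$. The contacts are not tips, so $r\ge1$ by the first paragraph of the proof of Lemma 2.4.

The *section* at $\sigma$ is the part of the two spokes within distance $r-1$ of $\mu(\sigma)$. The sections with $0<\sigma<L$ form a *channel*. Their ends trace two forced arcs, the *walls*, which coincide if $r\equiv1$. A curve in $P$ can enter a channel only through its two end sections.

For a thick channel, let $\beta=\min(r-1)$ and define

$$\Phi(\sigma,y)=\mu(\sigma)+\frac{|y|}{\beta}\,(r(\sigma)-1)\,u_{\operatorname{sign}y}(\sigma)$$

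on $[0,L]\times[-\beta,\beta]$. By the estimates above, the derivative of $\Phi$ is within $O(\zeta)$ of a fixed isometry. So $\Phi$ changes all distances by a factor $1\pm O(\zeta)$.

Let $P_0$ be the compact set that remains of $P$ when all channels are removed.

**Lemma 4.1.** *We have $|\partial P_0|=O(\varepsilon A)$. The part of $T$ in $P_0$ has length at least $\operatorname{area}(P_0)/2-O(\varepsilon A)$.*

*Proof.* Every point of $\partial P$ lies on a spoke. Spokes of length at least $W$ are disjoint and sweep an area of at least $(W-1)/2$ per unit length of $\partial P$. They therefore account for length $O(\varepsilon A)$. The rest of $\partial P_0$ comes from end sections, short pieces, trimmed portions, and vertices of the medial axis with $r\le W$. It consists of $n\,\mathrm{poly}(1/\varepsilon)$ arcs of length $O(K)$.

The set $(T\cap P_0)\cup\partial P_0$ has $n\,\mathrm{poly}(1/\varepsilon)$ components, and its unit neighborhood contains $P_0$. The second claim follows from (E2). ∎

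### 4.2 Patterns

The *parity* of a channel is the number, modulo $2$, of maximal subpaths of $T$ in the channel that join its two end sections.

**Lemma 4.2.** *For each channel and each $j\in\{0,1\}$, we can compute in time $2^{\mathrm{poly}(1/\varepsilon)}$ a description of a multigraph $\Gamma_j$ in the closure of the channel with these properties.*

1. *It contains the walls, comes within distance $1$ of every point of the channel, and is connected once the end sections are added.*
2. *Its odd vertices lie on the end sections, and their number on each is congruent to $j$ modulo $2$.*
3. *If the channel has parity $j$, then $|\Gamma_j|$ is at most $1+O(\varepsilon)$ times the length of $T$ in the channel.*

*Proof.* In a thin channel, take each distinct wall once, and add another copy of one wall if this is needed for property 2. Property 1 is clear. The walk $T$ also traverses the walls. If the extra copy is needed, then deleting one copy of each wall from $T$ leaves, by parity, a path between the end sections. This path has length at least $(1-O(\zeta))L$, which gives property 3.

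Divide a thick channel into *blocks*, the images under $\Phi$ of consecutive copies of $R=[0,K]\times[-\beta,\beta]$. Let $o,o'$ be the lower corners of $R$. A *pattern* of parity $j$ is a curve in $R$ that contains $\partial R$, starts at $o$, and ends at $o$ if $j=0$ and at $o'$ if $j=1$. It is *loose* if it comes within distance $1+h$ of every point of $R$. It is *safe* if it is polygonal and every point of $R$ is within distance $1-h$ of $\partial R$ or of one of its vertices.

*From loose to safe.* Apply Lemma 2.6 to a loose pattern, with $X=R$. If $p$ is farther than $1-h$ from $\partial R$, the sector in that lemma lies in $R$ by convexity. So detours of relative length $O(\varepsilon)$ visit a lattice point within distance $1-h$ of every such $p$.

Next apply Lemma 2.7 with $Y$ consisting of $\partial R$ and these lattice points, and round the vertices on $\partial R$ to a fixed fine subdivision of $\partial R$. The result is a safe pattern, longer by a factor $1+O(\varepsilon)$. It has $\mathrm{poly}(1/\varepsilon)$ vertices, all from a fixed set of $\mathrm{poly}(1/\varepsilon)$ points. We find the shortest safe pattern of this form by exhaustive search.

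*The multigraph.* Copy this pattern into each block. Map its vertices and its parts along $\partial R$ by $\Phi$, and replace its other edges by shortest paths in the block. Since $(1-h)(1+O(\zeta))\le1$, the union $\Gamma_j$ of the copies has properties 1 and 2.

*The lower bound.* Suppose that the channel has parity $j$. The walk $T$ leaves a section as often as it enters it. So the subpaths of $T$ in any block have, modulo $2$, exactly $j$ ends on each of the two bounding sections. Add these two sections, and double portions of them so that the only possible odd vertices are the images of $o$ and $o'$. This costs $O(W)$.

The result is connected, contains the boundary of the block, and comes within distance $1$ of every point of the block. An Euler trail of it is therefore mapped by $\Phi^{-1}$ to a loose pattern of parity $j$. The length of $T$ in the block is at least $K=W/\zeta$, so the added cost is negligible. Summing over the blocks gives property 3. ∎

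### 4.3 Assembling the toolpath

Form a graph whose vertices are the components of $P_0$ and whose edges are the channels. The channels of parity $1$ form a subgraph with even degrees, since $T$ is closed.

Choose a value $j$ for every channel so that the channels with value $1$ form a subgraph with even degrees and $\sum|\Gamma_j|$ is minimum. This is a minimum-weight even subgraph problem with weights of either sign, which is solvable in polynomial time by matching [12]. In thick channels we use the number of blocks times the length of the pattern as the cost. This is at least $(1-O(\zeta))|\Gamma_j|$ and obeys the same bound as in Lemma 4.2. The chosen multigraphs thus have total length at most $1+O(\varepsilon)$ times the length of $T$ outside $P_0$.

We clear $P_0$ with its boundary and parallel strips, as in [2]. Take $\partial P_0$ and the chords of $P_0$ on the horizontal lines $y\in2\mathbb Z$. Each point of $P_0$ is within distance $1$ of this set. The chord points whose vertical unit segments in both directions lie in $P_0$ have total length at most $\operatorname{area}(P_0)/2$. The other chord points have total length $O(|\partial P_0|)$.

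To repair parities we use a *frame*. It consists of $\partial P_0$, the chords on every $W$th line, and one vertical segment for each hole of each component of $P_0$. This segment runs upward from a highest point of the hole until it meets one of those chords or the boundary, so its length is at most $2W$. By induction on the height of the holes, the frame is connected within each component of $P_0$. Its length is $O(\varepsilon A)$.

Take the union of the frame, the remaining chords, and the chosen $\Gamma_j$. This multigraph is connected and lies in $P$. It contains $\partial P$ and comes within distance $1$ of all of $P$, so it sweeps $P\oplus D=S$.

All its odd vertices lie on the frame, and by the choice of the values $j$, each component of $P_0$ has an even number of them. Doubling suitable edges of a spanning forest of the frame makes all degrees even. An Euler tour is then a toolpath. By Lemma 4.1, its length is at most

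$$(1+O(\varepsilon))|T|+O(\varepsilon A)=(1+O(\varepsilon))\mathrm{OPT}.$$

The compressed description consists of $P_0$, the vertical segments, and the walls, map $\Phi$, and chosen pattern of each channel. To expand it, one clips the horizontal lines, copies the patterns, doubles edges of the frame, and takes an Euler tour. Rescaling $\varepsilon$, we obtain our main result.

**Theorem 4.3.** *For every pocket bounded by $n$ line segments and circular arcs that has a toolpath, and every $\varepsilon>0$, a description of a toolpath of length at most $(1+\varepsilon)\mathrm{OPT}$ can be computed in time $n^{\mathrm{poly}(1/\varepsilon)}$. The segments and arcs of the path can be listed from the description in time polynomial in $n$ and their number.*

## 5 Concluding remarks

The exponent of our running time depends on $\varepsilon$, because Lemma 3.4 gives logarithmic treewidth. We do not know whether time $f(\varepsilon)\,n^{O(1)}$ is possible. Our proof also depends on the tool being round, since the short spikes of Lemma 2.6 do not help a square tool that moves diagonally.

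The theorem applies in particular to the pocket swept by any component of the region of bounded convex curvature computed by Abrahamsen and Thorup [1]. The path that we return for that pocket may, however, turn sharply. Approximating the shortest toolpath when the entire path must obey a curvature bound remains open.
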